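\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\A{{\mathcal A}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\g{{\mathfrak g}}
\def\Loop{{\sf L}}
\def\n{{\sf n}}
\def\tr{{\rm tr}}
\def\Aut{{\rm Aut}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}

\title{The uniqueness of the master field on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the holonomy fields on the plane, with values in an arbitrary tracial von Neumann algebra, which are invariant under area-preserving homeomorphisms, have no jumps, and are uncorrelated on disjoint discs. They are the tensor products of an abelian field, of Yang-Mills fields of compact simple groups, and of rescaled copies of the master field.

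For a field which generates a factor, the assumption on correlations is superfluous, and only master fields and a phase remain. We assume neither freeness, nor the Makeenko-Migdal equations, nor the existence of matrix approximations.

The proof rests on a classification of the positive multiplicative weight systems on chord diagrams. Its central step shows that positivity and the Jacobi identity leave only two possibilities: a compact simple Lie algebra, or the planar calculus of 't Hooft.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section*{Introduction}

\subsection{The master field}

Let $\Loop$ be the group of rectifiable loops in $\R^2$ based at the origin, taken modulo tree-like loops. To a compact connected Lie group $G$, with an invariant scalar product on its Lie algebra, the Yang-Mills measure associates $G$-valued random variables $(H_l)_{l\in\Loop}$. The loops of a graph have bases made of lassos, one around each bounded face. The holonomies of these lassos are independent Brownian motions on $G$, evaluated at the areas of the faces. A unitary representation $\rho$ of $G$ then yields the function
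\[\chi_{G,\rho}(l)=\E\big[\tr\,\rho(H_l)\big],\]
where $\tr$ is the normalised trace.

After 't Hooft \cite{tHooft}, physicists came to expect that gauge theories have a universal deterministic limit as the group grows, the \emph{master field} \cite{Witten}. Singer \cite{Singer} proposed to see it as a connection with values in a ${\rm II}_1$ factor. L\'evy \cite{Levy} proved that for the defining representations of the unitary, orthogonal and symplectic groups, suitably normalised, $\chi_{G,\rho}$ converges to one and the same function $\Phi$ (see also \cite{AS}). It is described as above, with mutually free unitary Brownian motions \cite{Biane} in place of independent ones. Convergence has since been established on the sphere \cite{DN} and in higher genus \cite{Dahlqvist}.

These results construct one object at $N=\infty$, but do not say whether there are others. Other groups, representations or actions might have other limits, and there might be infinite-dimensional gauge theories which are not limits at all. As L\'evy points out, $\Phi$ can be regarded as a character of $\Loop$. The question is thus of the kind which Thoma \cite{Thoma} answered for the infinite symmetric group, and we answer it for fields without jumps.

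\subsection{Holonomy fields}\label{axioms}

Let $\A$ be a von Neumann algebra with a faithful normal tracial state $\tau$. By a \emph{holonomy field} we mean a family $(h_l)_{l\in\Loop}$ of unitaries which generates $\A$ and has the following properties. Its distribution is determined by the function $\chi(l)=\tau(h_l)$.

\smallskip
${\rm HF}_1$. For all loops $l_1,l_2$, one has $h_{l_1l_2}=h_{l_2}h_{l_1}$.

${\rm HF}_2$. The map $l\mapsto h_l$ is continuous from the topology of $1$-variation to $L^2(\A,\tau)$.

${\rm HF}_3$. If two piecewise affine loops are related by a homeomorphism of $\R^2$ which preserves the origin, the orientation and the area, then $\chi$ takes the same value on them.

${\rm HF}_4$. If $l$ is a simple piecewise affine loop enclosing an area $t$, then $\tau(|h_l-1|^4)=o(t)$ as $t\to0$.

\smallskip
The last property is Lindeberg's condition, and expresses the absence of jumps. We say that the field is \emph{uncorrelated} if in addition:

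\smallskip
${\rm HF}_5$. If two piecewise affine loops $l_1,l_2$ lie in closed polygonal discs which meet only at the origin, then $\chi(l_1l_2)=\chi(l_1)\chi(l_2)$.

\smallskip
This is implied by classical independence with gauge invariance, and by freeness, but it prescribes no rule for alternating products.

\subsection{The classification}

Let $\n_l$ be the winding number function of $l$, and $\sqrt b\,l$ its dilation by $\sqrt b$. Our main result (Theorem \ref{main}) is that the uncorrelated holonomy fields are exactly those for which
\begin{equation}\label{formula}
\chi(l)=\exp\Big(i\theta\int\n_l-\frac{\sigma}{2}\int\n_l^2\Big)\;\prod_{j\in J}\Phi\big(\sqrt{b_j}\,l\big)\;\prod_{k\in K}\chi_{G_k,\rho_k}(l).
\end{equation}
Here $\theta\in\R$, $\sigma\geq0$, $b_j>0$, and the sets $J$ and $K$ are at most countable. Each $G_k$ is a compact simple group with an invariant scalar product, $\rho_k$ is a non-trivial irreducible representation on which the Laplacian acts by $-c_k$, and $\sum b_j+\sum c_k<\infty$.

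A master field in the sense of physicists is a single configuration, with no randomness left. This means that $\chi$ is not an average of other characters or, equivalently, that $\A$ is a factor. We show that ${\rm HF}_5$ is then automatic, and that
\begin{equation}\label{formula factor}
\chi(l)=\exp\Big(i\theta\int\n_l\Big)\prod_{j\in J}\Phi\big(\sqrt{b_j}\,l\big).
\end{equation}
This is Theorem \ref{factor}. Up to tensor products, dilations and a phase, the master field is therefore unique, and freeness is a consequence of symmetry.

The closest earlier results assume the structure which we derive. Gabriel \cite{Gabriel} classified the planar Markovian holonomy fields with values in a given compact group. C\'ebron, Dahlqvist and Gabriel \cite{CDG} classified the fields whose restrictions to disjoint discs are \emph{assumed} to be free, and characterised the master field among them by its continuity in norm. The axiomatic descriptions in \cite{Levy,DN} include the Makeenko-Migdal equations. The fields of \cite{CDG} with a non-zero L\'evy measure show that ${\rm HF}_4$ cannot be dropped. We do not treat fields with jumps.

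\subsection{Weight systems}

The group of area-preserving homeomorphisms acts on lassos through braids, an idea which we take from \cite{Gabriel,CDG}; for braids as a distributional symmetry, see also \cite{GK}. On small loops, a field reduces to a generalised Brownian motion in the sense of \cite{BS,GM}, that is, to a positive function on chord diagrams. Braid invariance becomes the four-term relation of knot theory \cite{BarNatan}. Most of our work goes into the classification of these positive weight systems (Theorem \ref{weights}).

When a finite value is prescribed for the closed loop, which plays the role of the dimension of the Lie algebra, reflection positivity is known to characterise Lie algebra weight systems \cite{RSS}. Here there is no such value, and the point is to understand infinite dimension. We do so with graphs with four legs, on which Vogel \cite{Vogel} based his universal Lie algebra. Positivity forces one particular vector to have squared norm $0$ or $\frac12$. In the first case we construct a finite dimension and apply the theorem of Doplicher and Roberts \cite{DR}. In the second we obtain the planar rules. The arguments by which we obtain atoms and integer multiplicities are in the spirit of Okounkov's proof of Thoma's theorem \cite{Okounkov}. The analogous positivity problem for horizontal chord diagrams is posed in \cite{CSS}.

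\subsection{Structure of the paper}

The first part is algebraic and makes no mention of loops. Section \ref{sec hilbert} sets up Hilbert spaces of diagrams, Section \ref{sec graphs} proves the alternative just described, and Section \ref{sec line} completes the classification of weight systems. The second part concerns the plane. In Section \ref{sec loops} we show that a field is determined by a drift and a weight system, and in Section \ref{sec final} we prove \eqref{formula} and \eqref{formula factor}.

\part{Positive weight systems}

The goal of this part is Theorem \ref{weights}. We first split a weight system into homogeneous pieces. We then identify, for each piece, the object which plays the role of the Lie algebra, and finally the one which plays the role of the representation.

\section{Diagrams and their Hilbert spaces}\label{sec hilbert}

\subsection{First main result}

A chord diagram $D$ is a partition by pairs of a finite ordered set, drawn on a line. We write it as a word in letters $Y_a,Y_b,\ldots$, each of which occurs twice, and we denote by $|D|$ its number of chords. Let $w$ be a complex function on chord diagrams, equal to $1$ on the empty one. On the free algebra generated by $Y_1,Y_2,\ldots$, with $Y_i^*=-Y_i$, set
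\begin{equation}\label{wick}
\tau_w(Y_{i_1}\cdots Y_{i_n})=\sum_D w(D),
\end{equation}
the sum being over the diagrams on $\{1,\ldots,n\}$ whose chords join equal indices. We call $w$ an \emph{admissible weight system} if it has the following properties.

\smallskip
${\rm W}_1$. Positivity: $\tau_w(P^*P)\geq0$ for all $P$.

${\rm W}_2$. Multiplicativity: $w(DD')=w(D)w(D')$ for juxtaposed diagrams.

${\rm W}_3$. The four-term relation: let $P$ be a word in which $Y_2$ occurs once and every other letter twice or not at all. Then $\tau_w(\delta P)=0$, where $\delta$ is the derivation which sends $Y_1$ to $[Y_2,Y_1]$ and the other letters to $0$.

\smallskip
We set $c=c(w)=-w(Y_aY_a)\geq0$. There are three basic examples.
\begin{itemize}
\item The \emph{Gaussian} weight system is $w(D)=(-\sigma)^{|D|}$, with $\sigma\geq0$.
\item The \emph{compact} weight system $w_{\g,\rho}$ is attached to a compact simple Lie algebra $\g$, with an invariant scalar product, and a non-trivial irreducible representation $\rho$. One replaces $Y_a$ by $\rho(X_a)$, sums over an orthonormal basis $(X_a)$, and takes the normalised trace.
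\item The \emph{free} weight system with parameter $b>0$ is equal to $(-b)^{|D|}$ if $D$ has no crossing, and to $0$ otherwise. It is the limit of $w_{\mathfrak{su}(N),\C^N}$, with suitable scalar products.
\end{itemize}
The convolution $(w*w')(D)=\sum_{D=D_1\sqcup D_2}w(D_1)w'(D_2)$ describes the variables $Y_i\otimes1+1\otimes Y_i'$. It preserves admissibility. We shall see that $|w(D)|\leq c^{|D|}$, so that countable convolutions converge when $\sum c(w_j)<\infty$.

\begin{theorem}\label{weights}
Every admissible weight system is the convolution of a Gaussian weight system and of at most countably many free or compact ones.
\end{theorem}

\subsection{Graphs}

A \emph{graph} has trivalent vertices, each with a cyclic order, and free ends called \emph{legs}. We write a vertex as $f_{abc}$; a repeated index stands for an edge and a free index for a leg. A single strand is a graph with two legs. Linear combinations of graphs are taken modulo the antisymmetry of $f$ and the Jacobi identity
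\begin{equation}\label{jacobi}
s_2+s_3+s_4=0,\qquad s_2=f_{12\alpha}f_{34\alpha},\quad s_3=f_{13\alpha}f_{42\alpha},\quad s_4=f_{14\alpha}f_{23\alpha}.
\end{equation}

A \emph{diagram} is obtained by attaching some legs of a graph to the line, at least one in each component. An attached leg $a$ is written $Y_a$, and we impose
\begin{equation}\label{stu}
Y_aY_b-Y_bY_a=f_{abc}Y_c.
\end{equation}
We use the following facts from \cite{BarNatan} (see also \cite[Chap.~4 and 5]{CDM}). A function which satisfies ${\rm W}_3$ extends uniquely to diagrams without free legs, and is invariant under cyclic permutation of the attached legs. Every such diagram is a polynomial in the \emph{connected} ones, those whose graph is connected. Hence a multiplicative weight system is determined by its values on connected diagrams, and convolution adds these values.

A connected graph whose legs are divided into inputs and outputs, with at least one of each, acts on graphs and diagrams by gluing. Exchanging inputs and outputs is denoted by $*$. We shall use the following operations.
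\begin{itemize}
\item The \emph{split} $(Fv)_{12}=f_{120}v_0$, the \emph{merge} $F^*$, and $C=F^*F$.
\item The split $W_i$ which grafts a new leg $\alpha$ on the leg $i$, so that $(W_iv)_{i\alpha}=f_{i\alpha0}v_0$.
\item For $i\neq j$, the transposition $\sigma_{ij}$ and the exchange $a_{ij}=-W_i^*W_j$. As a graph with inputs $3,4$ and outputs $1,2$, the operation $a_{12}$ is $-s_3$.
\end{itemize}
The Jacobi identity implies that every graph $\Gamma$ is invariant, in the sense that
\begin{equation}\label{invariance}
\sum_iW_i\Gamma=0,
\end{equation}
and that
\begin{equation}\label{relations}
(1-\sigma_{12})a_{12}=FF^*,\quad a_{12}F=\tfrac12FC,\quad (a_{1j}+a_{2j})F=Fa_{0j},\quad [a_{12},a_{13}+a_{23}]=0.
\end{equation}
The next lemma is standard (see \cite{Vogel,CDM}).

\begin{lemma}\label{graphs}
1. A graph vanishes if it has an edge whose removal leaves a component without legs.

2. Let $G$ be a connected graph without legs. The connected graph with two legs $G_e$ obtained by cutting a non-separating edge $e$ is symmetric and does not depend on $e$. Connected graphs with two legs slide through vertices, and commute with each other.

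3. A connected graph with at least two legs is a linear combination of graphs obtained from trees by successive merges.
\end{lemma}

\begin{proof}
If the edge in the first assertion joins two vertices, apply \eqref{invariance} to the part without legs. This proves the second assertion when $G$ has a bridge. Otherwise, remove a vertex of $G$ to get a graph $T$ with three legs, and let $G_1,G_2,G_3$ be the three cuts at this vertex, with their first leg on the side of $T$. Joining the new leg to the leg $k$ in \eqref{invariance} for $T$ shows that $G_i$ is the transpose of $G_j$, where $\{i,j,k\}=\{1,2,3\}$. The three cuts are thus equal and symmetric. Sliding follows from \eqref{invariance}, and commutation from sliding. A connected graph with one leg has the form $f_{abc}T_{bc}$, where $T$ is symmetric or consists of two parts with one leg, so that it vanishes. This completes the first assertion.

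For the third, consider a graph with a cycle. By the Jacobi identity we may replace each pendant tree by its legs, grafted one by one on the edge which carried it. If a leg is now grafted on a cycle, the graph is the merge of a connected graph with fewer independent cycles, and we proceed by induction. If not, the first assertion applies.
\end{proof}

\subsection{Hilbert spaces}

Fix an admissible $w$. For a diagram $\xi$, let $\xi^*$ be obtained by reversing the line and changing each $Y_a$ into $-Y_a$. On complex combinations of diagrams with free legs labelled by a finite set $I$, set $\langle\xi,\eta\rangle=w(\xi^*\eta)$, legs with the same label being joined.

This form is non-negative. Indeed, \eqref{stu} reduces every diagram to words without vertices. Average each repeated index of these words over $M$ new values, apply ${\rm W}_1$, and let $M$ tend to infinity. Let $H_I$ be the resulting Hilbert space; this is the construction of \cite{GM}.

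Let $\ell_i\xi=Y_i\xi$, where $i\notin I$. Cyclic invariance and ${\rm W}_2$ give $\|\ell_i\xi\|^2=c\|\xi\|^2$. Up to a sign, $\ell_i^*$ attaches the leg $i$ at the left end of the line. Reading a chord diagram from right to left as a product of operators $\ell_i$ and $\ell_i^*$, we find
\begin{equation}\label{bound}
|w(D)|\leq c^{|D|}.
\end{equation}

\begin{lemma}\label{bounded}
A connected graph $\Gamma$ with $v$ vertices, at least one input and at least one output, acts on the spaces $H_I$ with norm at most $(4c)^{v/2}$, and its adjoint is $\Gamma^*$.
\end{lemma}

\begin{proof}
Removing a vertex by \eqref{stu} doubles the number of terms and adds one attached leg. By \eqref{bound}, $|\langle\xi,(\Gamma^*\Gamma)^k\xi\rangle|\leq M_\xi(4c)^{vk}$ for every combination of diagrams $\xi$, with $M_\xi$ independent of $k$. Iterating the Cauchy-Schwarz inequality gives $\|\Gamma\xi\|^2\leq(4c)^v\|\xi\|^2$.
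\end{proof}

\subsection{Homogeneous weight systems}

We say that $w$ is \emph{homogeneous} if each connected graph with two legs acts on all the spaces $H_I$ by one scalar, and if the scalar $C$ is not zero.

\begin{proposition}\label{atoms}
An admissible weight system is the convolution of a Gaussian one and of at most countably many homogeneous admissible ones.
\end{proposition}

\begin{proof}
By Lemmas \ref{graphs} and \ref{bounded}, the connected graphs with two legs, acting on a given leg, generate a separable commutative $C^*$-algebra. Let $\Omega$ be its spectrum and $p_B$ the spectral projection of a Borel set $B\subset\Omega$. It is a strong limit of a bounded sequence of combinations of graphs. It therefore slides through vertices, and commutes with the operations on the other legs and on the line.

Since $p_B^2=p_B$, placing $p_B$ on every edge of a diagram is compatible with \eqref{stu}, and defines an admissible weight system $w_B$. Set $\mu(B)=c(w_B)=\|p_BY_1\|^2$. On a connected diagram a single copy of $p_B$ suffices. Detaching the rightmost leg, we can write the value of $w_B$ as $\langle\eta,p_BY_1\rangle$. It is thus countably additive in $B$, and vanishes when $\mu(B)=0$.

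Suppose that $C\geq\epsilon>0$ on $B$. Computing with $w_B$, we have
\[\epsilon\mu(B)\leq\|FY_0\|^2=\|Y_1Y_2-Y_2Y_1\|^2\leq4\mu(B)^2.\]
Every Borel subset of $\{C\geq\epsilon\}$ has therefore measure $0$ or at least $\epsilon/4$, so that $\mu$ is purely atomic on $\{C>0\}$. Each atom gives a homogeneous weight system. On $\{C=0\}$ the operator $F$ vanishes, and the corresponding weight system is Gaussian.
\end{proof}

Multiplying $w(D)$ by $\lambda^{|D|}$ multiplies $C$ by $\lambda$ and preserves the three classes of examples. \emph{Until the end of Section \ref{sec line}, we assume that $w$ is homogeneous with $C=1$.}

\section{Connected graphs}\label{sec graphs}

\subsection{The spaces $K_n$}

For a connected graph $G$ without legs, let $\phi(G)\in\R$ be the scalar by which $G_e$ acts. The circle has the value $1$. For connected graphs $\Gamma,\Gamma'$ with the same $n\geq2$ legs, let $\langle\Gamma,\Gamma'\rangle$ be the value of $\phi$ on the graph obtained by joining their legs.

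Attaching any one leg to the line sends these graphs into a space $H_I$, and multiplies this form by $c$. The form is thus non-negative, and defines a real Hilbert space $K_n$. By Lemma \ref{bounded}, connected graphs act boundedly on these spaces, as long as they leave one leg untouched. Splits are isometric, and $K_2$ is spanned by the strand.

\begin{lemma}\label{null}
A combination $\Gamma$ of connected graphs which vanishes in $K_n$ acts by $0$ on the spaces $H_I$, for any choice of inputs and outputs. Attaching all its legs to the line gives a diagram of weight $0$.
\end{lemma}

\begin{proof}
By \eqref{stu}, it suffices to consider $\Gamma$ with all its legs attached to the line, together with some chords. Read this diagram from right to left. At the first leg of $\Gamma$, we apply some $\ell_i$, followed by $\Gamma$ as an operator with one input. For this operator, $\Gamma^*\Gamma$ is the scalar $\|\Gamma\|^2=0$.
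\end{proof}

From \eqref{invariance} we get, on $K_n$ with $n\geq3$,
\begin{equation}\label{degree}
\sum_{j\neq i}a_{ij}=1\qquad\text{for each leg }i.
\end{equation}
In particular, $a_{ij}=\frac12$ on $K_3$.

Let $S$ be a non-empty proper set of legs. An \emph{$S$-gluing} is a graph obtained by joining, along one or more edges, a connected graph which carries the legs of $S$ and a connected graph which carries the others. Let $K_n^S$ be the closed span of the $S$-gluings. It is unchanged if $S$ is replaced by its complement, and it is the whole space if $|S|=1$.

\begin{lemma}\label{gluing}
1. A connected graph acting on legs outside $S$ maps $K^S_n$ into $K^S_m$.

2. The projection on $K_n^S$ is, simultaneously for all $n$, the strong limit of a bounded sequence of self-adjoint combinations of connected graphs with inputs and outputs $S$.

3. If $S\cap S'\neq\varnothing$ and $S\cup S'$ is proper, then $K_n^S\cap K_n^{S'}\subset K_n^{S\cup S'}$.
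\end{lemma}

\begin{proof}
The first assertion is clear on gluings. The connected graphs with inputs and outputs $S$ span a $*$-algebra, whose ranges lie in $K^S_n$. They span $K_n^S$, because an $S$-gluing is in the range of a connected graph $A$ with outputs $S$, and $A$ and $AA^*$ have the same closed range. An approximate unit of this algebra gives the second assertion. The third follows, since the product of connected graphs on $S$ and on $S'$ is connected.
\end{proof}

\subsection{Four legs: the alternative}

On $K_4$, \eqref{degree} gives $a_{12}=a_{34}$, $a_{13}=a_{24}$ and $a_{14}=a_{23}$. For $j\in\{2,3,4\}$, write $a_j=a_{1j}$ and $\sigma_j=\sigma_{1j}$, so that $a_2+a_3+a_4=1$. Let $K\subset K_4$ be the subspace fixed by the three double transpositions. It contains the unit vectors $s_j$ of \eqref{jacobi}, and it is stable under the $a_j$ and the $\sigma_j$. On $K$, the $\sigma_j$ generate an action of the symmetric group of $\{2,3,4\}$, in which $\sigma_j$ fixes $a_j$ and exchanges the two others.

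Let $P_j$ be the projection on $s_j$. We have $a_js_j=\frac12s_j$ and
\begin{equation}\label{rank one}
(1-\sigma_j)a_j=P_j\quad\text{on }K.
\end{equation}
Indeed, by \eqref{relations}, $(1-\sigma_2)a_2$ is the projection $FF^*$ on the legs $1,2$. On $K$ it is also the same projection on the legs $3,4$. Its range is thus obtained from $K_2$ by two splits, and is spanned by $s_2$.

Expanding $(a_3+a_4)(\sigma_3+\sigma_4-1)$ and using $a_3\sigma_4=\sigma_4a_2$ and $a_4\sigma_3=\sigma_3a_2$, we find the identity on which this section rests:
\begin{equation}\label{key}
(1-a_2)(\sigma_3+\sigma_4-1)=(\sigma_3+\sigma_4)a_2-P_3-P_4\quad\text{on }K.
\end{equation}

\begin{proposition}\label{alternative}
At least one of the following holds.
\begin{itemize}
\item \emph{The planar case:} the operators $q_{ij}=2a_{ij}$ are projections on all the spaces $H_I$.
\item \emph{The compact case:} $s_2,s_3,s_4$ belong to $K_4^S$ for every $S$.
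\end{itemize}
\end{proposition}

\begin{proof}
Let $n_2\in K$ be the projection of $s_3$ on $\ker a_2$. Since $\sigma_2s_3=s_3+s_2$ and $s_2\perp\ker a_2$, the vector $n_2$ is fixed by $\sigma_2$. Set $n_3=\sigma_4n_2$ and $n_4=\sigma_3n_2$.

We claim that $n_2\perp K_4^{\{1,2\}}$. Consider a gluing of $A$, which carries the legs $1,2$, and $B$, which carries $3,4$. The operator $B^*$ with inputs $3,4$ commutes with $a_{12}$, and sends $s_3$ into the range of $a_{12}$. It therefore kills $n_2$, and the scalar product of $n_2$ with the gluing is $\langle B^*n_2,A\rangle=0$.

On the other hand, $n_2\in K_4^{\{1,3\}}$. Indeed, $n_2$ is a limit of combinations of the graphs $a_2^ks_3$, $k\geq0$. These are ladders, with one rail joining $1$ to $3$ and the other joining $2$ to $4$. By symmetry, the vectors $n_2,n_3,n_4$ are pairwise orthogonal.

Set $m=\|n_2\|^2=\langle s_3,n_2\rangle=-\langle s_4,n_2\rangle$. Evaluating the quadratic form of \eqref{key} at $n_2$ gives
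\[-m=-2m^2.\]

If $m=0$, then $s_3$ lies in the closed range of $a_2$, hence in $K_4^{\{1,2\}}$. So do $s_2$ and $s_4$, and by symmetry we are in the compact case.

If $m=\frac12$, then $\langle s_3,n_2\rangle=\frac12$ and $\langle s_3,n_4\rangle=-\frac12$. Since $\|s_3\|=1$, this forces $s_3=n_2-n_4$. Similarly, $s_4=n_3-n_2$ and $s_2=n_4-n_3$. Applying \eqref{key} to $n_2$ gives $a_2(n_3+n_4)=\frac12(n_3+n_4)$. Together with $a_2s_2=\frac12s_2$, this yields $a_2n_4=\frac12n_4$, so that $2a_2^2s_3=a_2s_3$. As a graph, $a_{12}^k$ is $-a_2^{k-1}s_3$. By Lemma \ref{null}, $q_{12}^3=q_{12}^2$ on every $H_I$, and $q_{12}$ is self-adjoint.
\end{proof}

\subsection{The planar case}

\begin{proposition}\label{planar}
In the planar case there are vectors $e_\gamma\in K_n$, $n\geq3$, indexed by the cyclic orders of the legs, with the following properties.

1. Reversing $\gamma$ multiplies $e_\gamma$ by $(-1)^n$. Apart from this, the $e_\gamma$ are orthogonal, and $\|e_\gamma\|\leq1$.

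2. One has $q_{ij}e_\gamma=e_\gamma$ if $i$ and $j$ are neighbours in $\gamma$, and $q_{ij}e_\gamma=0$ otherwise.

3. One has $e_{123}=f_{123}$ and, for every list $\delta$ of at least two legs,
\[Fe_{0\delta}=e_{12\delta}-e_{21\delta},\qquad F^*e_{12\delta}=\tfrac12e_{0\delta}.\]
Merging two legs which are not neighbours in $\gamma$ sends $e_\gamma$ to $0$.

In particular, each connected graph with at least three legs is a combination of the $e_\gamma$, with coefficients which do not depend on $w$.
\end{proposition}

\begin{proof}
Say that a vector has \emph{type} $\gamma$ if it satisfies the equations of the second assertion. Types are unoriented cycles, and vectors of distinct types are orthogonal. The vertex $f_{123}$ has type $(1,2,3)$. By \eqref{degree}, $\sum_{j\neq i}q_{ij}=2$.

Let $v$ have type $(0,3,\ldots,n)$. By \eqref{relations}, $Fv$ is fixed by $q_{12}$ and by $q_{13}+q_{23}$, and is killed by $q_{1l}$ and $q_{2l}$ for $3<l<n$. The sum $q_{12}+q_{13}+q_{23}$ commutes with each of its terms. On its eigenspace for the eigenvalue $2$, the complementary projections add up to $1$, so that the three projections commute. Hence $v'=q_{23}Fv$ is fixed by $q_{12}$ and $q_{23}$ and killed by $q_{13}$, and $Fv=v'-\sigma_{12}v'$.

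We claim that $v'$ has type $(1,2,3,\ldots,n)$. The sum rule at the leg $2$ shows that $q_{2l}v'=0$ for $l\geq4$. The $q_{lm}$ with $l,m\geq4$, and the $q_{1l}$ with $3<l<n$, commute with $q_{23}$ and keep the values which they have on $Fv$. The sum rule at the leg $1$ then gives $q_{1n}v'=v'$, and the sum rule at each leg $l\geq4$ gives the value of $q_{3l}$.

By induction, a tree is a sum of vectors whose types are the cyclic orders in which it can be drawn in a disc. Given $\gamma$, draw any tree in a disc with its legs in this order, orient its vertices by the disc, and let $e_\gamma$ be its component of type $\gamma$. Two such trees are related by a sequence of flips of an inner edge. By \eqref{jacobi}, a flip changes the tree by a tree which cannot be drawn in the order $\gamma$. Thus $e_\gamma$ is well defined, and the first two assertions and the formula for $F$ follow. The formulas for merges follow from $F^*F=1$, $F^*\sigma_{12}=-F^*$ and $F^*=F^*q_{12}$. The last statement follows from Lemma \ref{graphs}.
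\end{proof}

\subsection{The compact case}

Assume now that we are in the compact case. Our aim is to show that joining two legs of a graph is a bounded operation.

\begin{lemma}\label{all}
For all $n$ and all $S$, one has $K_n^S=K_n$.
\end{lemma}

\begin{proof}
We first treat trees, by induction on $n$. For $n\leq4$ there is nothing to prove. A tree with $n\geq5$ legs has two disjoint pairs of legs, say $\{1,2\}$ and $\{3,4\}$, each of which comes from a split. By induction and Lemma \ref{gluing}, it lies in $K_n^S$ whenever $S$ avoids one of these pairs. This applies to $\{2,5,\ldots,n\}$ and $\{4,5,\ldots,n\}$, hence to their union, hence to its complement $\{1,3\}$. We obtain in this way all pairs $S$, and all $S$ by taking unions.

A merge preserves the property of lying in every $K^S$, because $S$ or its complement avoids the new leg. We conclude by Lemma \ref{graphs}.
\end{proof}

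\begin{lemma}\label{singlets}
On $K$, the operator $1-a_2$ has closed range and a kernel of dimension at most $1$.
\end{lemma}

\begin{proof}
Let $R=W_1+W_2$, and write $R_\alpha$ to name the new leg. The operator $L=R^*R=2-2a_{12}$ commutes with $R$, and $R_\alpha R_\beta-R_\beta R_\alpha=f_{\alpha\beta\gamma}R_\gamma$. Taking norms gives $\langle v,Lv\rangle\leq4\langle v,L^2v\rangle$. The spectrum of $L$ thus avoids $(0,\frac14)$, and the range is closed.

By symmetry, we may study the kernel of $1-a_3$. Let $v\in K$ with $a_3v=v$, so that $(W_1+W_3)v=(W_2+W_4)v=0$. For a connected graph $\Gamma$ with at least three legs, let $v_{ij}\Gamma$ be obtained by gluing the legs $3,4$ of $v$ to the legs $i,j$ of $\Gamma$. This makes sense because $\Gamma$ acts boundedly on $v$. The two relations above say that $v_{ij}$ commutes with any split or merge which produces at most one of the legs $i,j$.

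Since $v\in K$, the vector $v_{12}f_{123}$ is antisymmetric in $1,2$. By \eqref{relations} and since $a_{12}=\frac12$ on $K_3$, it is fixed by $FF^*$. It is therefore equal to $\lambda f_{123}$, with $\lambda=\langle s_2,v\rangle$. Hence $v_{ij}\Gamma=\lambda\Gamma$ when $i$ and $j$ come from one split. By induction on the splits and merges which build $\Gamma$, the same holds for all $\Gamma$. If $\lambda=0$, then $v$ is orthogonal to all $\{1,2\}$-gluings, and $v=0$ by Lemma \ref{all}.
\end{proof}

For a connected graph $v$ with four legs, let $T(v)$ be the value of $\phi$ on the graph obtained by joining $1$ to $3$ and $2$ to $4$.

\begin{lemma}\label{identity}
There is a vector $E\in K_4$ such that $T(v)=\langle E,v\rangle$ for every connected graph $v$. With inputs $3,4$ and outputs $1,2$, it acts as the identity on $K_n$ for $n\geq3$.
\end{lemma}

\begin{proof}
In this proof, gluing means $\{1,2\}$-gluing. The gluings span a dense subspace of $K_4$. If $v$ is the gluing of $A$ and $B$, then $T(v)=\langle A,B\rangle$.

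By Lemmas \ref{gluing} and \ref{all}, there are self-adjoint combinations $u_k$ of graphs with two inputs and two outputs which converge boundedly and strongly to $1$. Set $\Pi=\frac12(1+\sigma_{12})$ and $u_k^+=\Pi u_k\Pi$. As a vector, $u_k^+$ lies in $K$ and is fixed by $\sigma_2$. For every gluing $v$,
\begin{equation}\label{weak}
\langle u_k^+,v\rangle\longrightarrow T(\Pi v).
\end{equation}
The vector $a_2u_k^+$ is obtained by letting $u_k^+$ act on two legs of $-s_3$, so that it is bounded in $k$. By \eqref{key} and Lemma \ref{singlets}, $(\sigma_3+\sigma_4-1)u_k^+$ stays at a bounded distance from a fixed finite-dimensional subspace. On the vectors fixed by $\sigma_2$, the operator $\sigma_3+\sigma_4-1$ has only the eigenvalues $1$ and $-2$. Hence $u_k^+$ also stays at a bounded distance from a finite-dimensional subspace. Since \eqref{weak} holds on a dense subspace, $u_k^+$ is bounded, and $T\circ\Pi$ is bounded on the span of the gluings.

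By the definition of $T$, we have $T(a_3v)=T(v)$ and $T(a_2v)=-\langle s_3,v\rangle$, hence $T(a_4v)=\langle s_3,v\rangle$. Since $\sigma_2a_3=a_4\sigma_2$, this gives
\[T(v)=2T(\Pi a_3v)-\langle s_3,\sigma_2v\rangle.\]
If $v$ is a gluing, so is $a_3v$. Thus $T$ is bounded on the span of the gluings, where it is represented by a vector $E$. The equality $T(v)=\langle A,B\rangle$ says that $E$ acts as the identity. The symmetries of $T$ give $E\in K$ and $a_3E=E$. In particular $E\perp s_3$, and $\sigma_3E=E$ by \eqref{rank one}.

Let finally $v$ be any connected graph, and $G$ the graph without legs which defines $T(v)$. If $G$ has no bridge, it is $2$-connected, so that its two new edges belong to a common minimal cut. Then $v$ or $\sigma_{24}v$ is a gluing, and both $T$ and $E$ are invariant under $\sigma_{24}$. If $G$ has a bridge, then $T(v)=0$. In this case either $v=0$, or the bridge separates the legs $1,3$ from the legs $2,4$. In the latter case $a_3v=\frac12v$, so that $\langle E,v\rangle=0$.
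\end{proof}

\begin{proposition}\label{compact}
In the compact case there is a compact simple Lie algebra $\g$, endowed with the opposite of its Killing form, such that the evaluation of graphs on the structure constants of $\g$ identifies $K_n$ with $(\g^{\otimes n})^{\Aut(\g)}$ for all $n\geq2$. The vector $E$ corresponds to the identity of $\g\otimes\g$.
\end{proposition}

\begin{proof}
Let $\cap_{xy}$ be the operation which joins the legs $x,y$ of a connected graph with at least four legs. For $n\geq2$, define $\cup_{xy}:K_n\to K_{n+2}$ by gluing the leg $4$ of $E$ to some leg $i$, and renaming the legs $1,3,2$ of $E$ as $x,y,i$. This operator has norm $\|E\|$. By Lemma \ref{identity}, $\langle\cup_{xy}\Gamma',\Gamma\rangle=\langle\Gamma',\cap_{xy}\Gamma\rangle$. Hence $\cap_{xy}$ is bounded, and $\cup_{xy}$ is its adjoint and does not depend on $i$.

Both operators are symmetric in $x,y$. Choosing $i$ away from the other legs involved, we see that they commute with all operations on other legs, including other caps and cups. Moreover $\cap_{xy}\cup_{xy}=d$, where $d=\|E\|^2$. Finally $\cap_{yz}\cup_{xy}$ is the action of $E$ on the legs $z,i$, which merely renames $z$ as $x$.

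With these relations and the cyclic symmetry of $f$, every graph, connected or not, acts on the spaces $K_n$, provided that two legs are left untouched. This action is compatible with composition, juxtaposition and adjunction. A connected graph $G$ without legs acts by $d\phi(G)$. Complexifying and taking norm closures, we obtain a symmetric tensor $C^*$-category whose unit has only scalar endomorphisms. It is generated by one object, which is self-conjugate through a symmetric cup.

The theorem of Doplicher and Roberts \cite[Thm.~6.1]{DR} asserts that such a category, once completed under direct sums and subobjects, is the category of finite-dimensional unitary representations of a compact group $\mathcal G$. The cup makes the generating representation the complexification of a Euclidean space $\g$ of dimension $d$. The vertex becomes a real antisymmetric tensor which satisfies \eqref{jacobi}. So $\g$ is a Lie algebra, and $C=1$ says that its scalar product is the opposite of the Killing form. The invariant tensors of $\mathcal G$ are spanned by graphs. They are thus the invariant tensors of $\Aut(\g)$, which contains the image of $\mathcal G$.

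The evaluation of connected graphs multiplies scalar products by $d$, so that it embeds $K_n$ into $\g^{\otimes n}$. By Lemma \ref{identity}, the image of $E$ is the projection of the identity of $\g\otimes\g$ on the image of $K_4$. Both have squared norm $d^2$, so they are equal. Inserting $E$ between components turns every graph with at least two legs into a combination of connected ones, which proves surjectivity. Lastly, a connected graph vanishes on vectors taken in different simple ideals, whereas the identity does not. Hence $\g$ is simple.
\end{proof}

\section{Proof of the first main result}\label{sec line}

There remains to attach graphs to the line. In both cases, we first express $w$ on connected diagrams as a real combination of our examples. We then show that the coefficients are non-negative integers, using the fact that a real number $m$ is one as soon as
\begin{equation}\label{falling}
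m(m-1)\cdots(m-n+1)\geq0\quad\text{for all }n\geq1.
\end{equation}

\subsection{The compact case}

\begin{proposition}\label{line compact}
In the compact case, $w$ is a finite convolution of weight systems $w_{\g,\rho}$.
\end{proposition}

\begin{proof}
Set $\mathcal G=\Aut(\g)$. For a tensor $P\in\g_\C^{\otimes n}$ with $n\geq2$, represent the $\mathcal G$-average of $P$ by connected graphs, attach the legs to the line in order, and let $\psi(P)$ be the weight of the result. Set $\psi=0$ on $\g_\C$. By Lemma \ref{null} and \eqref{stu}, $\psi$ is a well-defined $\mathcal G$-invariant linear form on the augmentation ideal $U_+$ of the enveloping algebra of $\g_\C$. We give this algebra the involution for which $X^*=-X$ on $\g$.

By Proposition \ref{compact} and Lemma \ref{null}, the $\mathcal G$-equivariant endomorphisms of $\bigoplus_{n=1}^r\g_\C^{\otimes n}$ act on $\bigoplus_{n=1}^rH_{\{1,\ldots,n\}}$ by a $*$-representation. For $P\in U_+$ of degree at most $r$, the number $\psi(P^*P)$ is the expectation, in the vector $\sum_nY_1\cdots Y_n$, of the average of a positive operator of rank one. So it is non-negative. Tensoring this average with the identity of $\g^{\otimes k}$ shows in the same way that $\psi(P^*\Delta^kP)\leq M_Pc^k$, where $\Delta=-\sum X_a^2$.

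Complete $U_+$ for the scalar product $\psi(P^*Q)$. On this space $\Delta$ is bounded, hence so is the left action of $\g$. The space is therefore a sum of finitely many isotypic components. None of them is trivial, because $\g U_+=U_+$. Let $Z\in U_+$ be a central element which acts as the identity on all of them. For $X\in\g$ and $Q\in U_+$,
\[\psi(XQ)=-\langle X,Q\rangle=-\langle ZX,ZQ\rangle=\langle Z,XQ\cdot Z\rangle.\]
Thus $\psi$ factors through a finite sum of matrix algebras. Being $\mathcal G$-invariant, it is a finite combination of the traces $\tr\circ\rho$. The weight system $w_{\g,\rho}$ depends only on the $\mathcal G$-orbit $O$ of $\rho$, and we denote it by $w_O$. We have shown that $w=\sum_Om_Ow_O$ on connected diagrams, for finitely many real numbers $m_O$.

Fix $O$. Let $Z_O\in U_+$ be a $\mathcal G$-invariant element which acts by $1$ in the representations of $O$, and by $0$ in those of the other orbits which occur. Represent $Z_OY_i$ by a combination $\xi_i$ of connected diagrams with the free leg $i$, and consider
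\[\Big\|\prod_{i<j}(1-E_{ij})\,\xi_1\cdots\xi_n\Big\|^2.\]
This is the weight of a fixed combination of diagrams, hence a polynomial in the multiplicities $m_{O'}$. When these are non-negative integers, it is computed in a direct sum of copies of $\g$, acting on a tensor product. There $\xi_i$ is the sum of the letters $Y_i$ of the $m_O$ copies of type $O$, and $E_{ij}$ is the projection which requires $i$ and $j$ to lie in the same copy. The polynomial is therefore $c(w_O)^nm_O(m_O-1)\cdots(m_O-n+1)$. We conclude by \eqref{falling}.
\end{proof}

\subsection{The planar case}

By \eqref{stu} and Proposition \ref{planar}, we have the following \emph{exchange rule}: in a diagram containing $e_\gamma$, two legs of $e_\gamma$ which are consecutive on the line and are not neighbours in $\gamma$ can be exchanged.

The graph $e_{0ikj}$ is symmetric in $i,j$, and equal to $q_{kj}(f_{ik\alpha}f_{\alpha j0})$. Two applications of the formula for $F$ show that, acting on the leg $0$,
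\begin{equation}\label{insert}
e_{0ikj}\,e_{0\delta}=e_{ikj\delta}+e_{jki\delta}.
\end{equation}

\begin{lemma}\label{peak}
The vector $e_{0ikj}Y_iY_jY_k$ vanishes in $H_{\{0\}}$.
\end{lemma}

\begin{proof}
Define a bounded operator $N$ on $H_{\{0\}}$ by $(N\xi)_0=e_{0ikj}Y_kY_i\xi_j$. It is self-adjoint, because $e_{0ikj}=e_{jki0}$. By \eqref{insert}, $N^r\xi$ is a sum of $2^{r-1}$ terms
\[e_\gamma\,Y_{k_r}Y_{i_r}\cdots Y_{k_1}Y_{i_1}\xi_j,\]
where $\gamma$ is a cyclic order on $0,j,i_1,k_1,\ldots,i_r,k_r$. By induction on $r$, the neighbours of $0$ are among $j,i_1,\ldots,i_r$, and those of $k_s$ are $i_s$ and one of $j,i_1,\ldots,i_{s-1}$.

The exchange rule allows us to move all the letters $Y_{k_s}$ to the left end and to permute them freely. After this move, $e_\gamma$ may be replaced by its average over the permutations of $k_1,\ldots,k_r$. This is an average of $r!$ orthogonal vectors, so it has norm at most $(r!)^{-1/2}$. Hence $\|N^r\|\leq(2c)^r(r!)^{-1/2}$. A self-adjoint operator with this property is zero. The vector of the statement is $-(NY_0)^*$.
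\end{proof}

\begin{proposition}\label{line planar}
In the planar case, $2c$ is an integer, and $w$ is the convolution of $2c$ free weight systems with parameter $\frac12$.
\end{proposition}

\begin{proof}
For a cyclic order $\gamma$ on $\{1,\ldots,n\}$, write $w(\gamma)=w(e_\gamma Y_1\cdots Y_n)$. We claim that $w(\gamma)=0$ unless $\gamma$ is $(1,\ldots,n)$ or its reverse.

Orient each edge of the cycle $\gamma$ from left to right. By the exchange rule, the legs may be placed on the line in any order compatible with this orientation. Let $k=n$, and let $i,j$ be its neighbours. Unless $\gamma$ is the standard cycle, the arc from $i$ to $j$ which avoids $k$ is not a directed path. There is then a compatible order in which $i,j,k$ are consecutive, with $k$ last. As $i$ and $j$ are not neighbours, we may also symmetrise in them. By \eqref{insert}, or directly if $n=4$, the diagram now contains the vector of Lemma \ref{peak} as a block. Its weight is $0$, by cyclic invariance and the Cauchy-Schwarz inequality.

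For $n\geq4$, it follows from this claim, \eqref{stu} and Proposition \ref{planar} that
\[w(1,2,\ldots,n)=w(1,2,3,\ldots,n)-w(2,1,3,\ldots,n)=\tfrac12w(1,\ldots,n-1),\]
and $w(1,2,3)=-\frac c2$. Thus, on each connected diagram, $w$ is equal to $c$ times a number which is the same for all weight systems of the planar case.

Let $w_0$ be the free weight system with parameter $\frac12$. As a limit of the systems $w_{\mathfrak{su}(N),\C^N}$ it is homogeneous, and $\|[Y_1,Y_2]\|^2=\frac12$ gives $C=1$. It does not fall under the compact case, for otherwise the semicircular variable $Y_1$ would be a non-zero Gaussian matrix, by Proposition \ref{line compact}. Hence $w=mw_0$ on connected diagrams, with $m=2c$.

As a graph, $q_{12}=2(e_{3142}-e_{1342})$, so that $\langle Y_1Y_2,q_{12}Y_1Y_2\rangle=\frac c2$. For $w_0$ this is $\|Y_1Y_2\|^2$, and therefore $q_{12}Y_1Y_2=Y_1Y_2$. Consider now
\[\Big\|\prod_{i<j}(1-q_{ij})\,Y_1\cdots Y_n\Big\|^2,\]
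where the factors with smaller $j-i$ act first. This is a polynomial in $m$. If $m$ is a positive integer, each $Y_i$ is a sum over $m$ mutually commuting copies. On a given monomial, $q_{ij}$ acts by $0$ if $i,j$ are in different copies, and by $1$ if they are successive legs in one copy. The product thus keeps exactly the monomials whose legs are all in different copies, and the polynomial is $2^{-n}m(m-1)\cdots(m-n+1)$. We conclude by \eqref{falling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
Apply Proposition \ref{atoms}. Each homogeneous piece, once rescaled, falls under Proposition \ref{alternative}, and is described by Proposition \ref{line compact} or Proposition \ref{line planar}.
\end{proof}

\part{Holonomy fields on the plane}

We now return to the fields defined in Section \ref{axioms}. We extract a weight system from the holonomies of small loops, and show that no information is lost in doing so.

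\section{From loops to weight systems}\label{sec loops}

\subsection{Bouquets}

A \emph{bouquet} is a finite family of simple, positively oriented, piecewise affine loops based at the origin, which bound closed discs meeting only at the origin. We number them clockwise, and denote their holonomies by $x_1,\ldots,x_q$.

Two bouquets with the same list of areas are related by a homeomorphism as in ${\rm HF}_3$. This follows from the Schoenflies theorem, and from the theorem of Oxtoby and Ulam \cite{OU}, which corrects a homeomorphism between discs of equal areas into an area-preserving one with the same boundary values. The distribution of $(x_1,\ldots,x_q)$ is thus a character $\chi_t$ of the free group, which depends only on the list $t$ of areas. By ${\rm HF}_2$, applied to bouquets of triangles, $\chi_t$ extends continuously to $t\in[0,\infty)^q$, and it also describes all limits of bouquets. This has the following consequences (compare with \cite{Gabriel,CDG}).

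\smallskip
${\rm B}_1$. Deleting $x_i$, or permuting the $x_i$ cyclically, has the same effect on the list of areas. Replacing the pair $(x_i,x_{i+1})$ by $x_ix_{i+1}$ adds the two areas.

${\rm B}_2$. Replacing $(x_i,x_{i+1})$ by $(x_ix_{i+1}x_i^{-1},x_i)$ exchanges the two areas. Indeed, the conjugated loop is a limit of simple loops whose stem runs around the $i$-th one.

${\rm B}_3$. The characters $\chi_t$ determine $\chi$.

\smallskip
For the last point, trace a piecewise affine loop in a graph, and take the lasso basis associated with a spanning tree \cite[Section 4.3]{Levy}. The stems of the lassos can be pulled apart in a thin neighbourhood of the tree, and each boundary can be pushed slightly inside its face. The basis is thus a limit of bouquets. Finally, piecewise affine loops are dense.

We shall use ${\rm HF}_5$ only through the following consequence.

\smallskip
${\rm B}_4$. If $u$ is a word in $x_1,\ldots,x_p$ and $v$ a word in $x_{p+1},\ldots,x_q$, then $\tau(uv)=\tau(u)\tau(v)$.

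\smallskip
By ${\rm B}_1$, each $x_i$ is then uncorrelated with the algebra generated by all the others.

\begin{lemma}\label{central}
If $\A$ is a factor, then ${\rm B}_4$ holds.
\end{lemma}

\begin{proof}
Realise $v$ as the holonomy of a loop $m$, on a bouquet of triangles contained in a narrow sector. Let $r$ be a simple polygonal half-line issued from the origin, radial far from it. Let $m_R$ be the loop which follows $r$ up to its point at distance $R$, describes a congruent copy of $m$ placed on the left of $r$, and returns along $r$. Let $z_r$ be the weak limit of $h_{m_R}$ along a fixed ultrafilter as $R\to\infty$.

Suppose that $r'=r$, or that $r$ and $r'$ meet only at the origin. Two copies of $m$ hung on $r$ and $r'$ at very different large distances are traced on a limit of bouquets, made of two consecutive blocks. Hence $\tau(z_r^*z_{r'})$ is a number $\kappa$ which does not depend on $r$ and $r'$. For disjoint half-lines, it follows that $\|z_r-z_{r'}\|_2=0$. In particular, all straight half-lines give the same element $z$.

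Consider a triangle with vertices $0,p,p'$. The half-line which goes through $p$ to $p'$, and then continues radially, is disjoint from some straight half-line, so it also gives $z$. On the other hand, it gives the conjugate of $z$ by the holonomy of the triangle. Such holonomies generate $\A$, so that $z$ is central, hence equal to $\tau(v)$. Realising $u$ on a bouquet contained in a half-plane opposite to a straight half-line, we find $\tau(uv)=\tau(uz)=\tau(u)\tau(v)$.
\end{proof}

\subsection{Small loops}

In the rest of this section we consider a holonomy field which satisfies ${\rm B}_4$. Let $x$ be the holonomy of a positively oriented simple loop of area $t$. By ${\rm B}_1$, ${\rm B}_4$ and continuity,
\[\tau(x)=e^{t(i\theta-c/2)}\]
for some $\theta\in\R$, which we call the drift, and some $c\geq0$. In particular $\|x-1\|_2^2=O(t)$.

\begin{lemma}\label{lp}
For each $p<\infty$, one has $\|x-1\|_p=O(\sqrt t)$ as $t\to0$.
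\end{lemma}

\begin{proof}
Take $p\geq4$ and $t\leq1$, and write $x=x_1\cdots x_n$ with areas $t/n$. By ${\rm B}_4$, the elements $M_k=x_1\cdots x_k/\tau(x_1\cdots x_k)$ form a martingale, with increments $d_k$. The conditional expectations of $d_k^*d_k$ and $d_kd_k^*$ given the past are scalars of order $t/n$. By ${\rm HF}_4$, $\sum_k\|d_k\|_p^p$ tends to $0$ as $n\to\infty$.

The Burkholder inequality of Junge and Xu \cite[Thm.~5.1]{JX} bounds $\|M_n-1\|_p$, up to a constant depending on $p$, by the largest of $(\sum_k\|d_k\|_p^p)^{1/p}$ and the $L^p$ norms of the two conditioned square functions. Letting $n$ tend to infinity gives the result.
\end{proof}

\begin{proposition}\label{limit}
Consider bouquets whose areas are all equal to $\epsilon$. Along some sequence $\epsilon\to0$, the variables $(x_i-1)/\sqrt\epsilon$ converge in $*$-moments to variables $Y_i$ with distribution $\tau_w$, where $w$ is an admissible weight system and $c(w)=c$.
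\end{proposition}

\begin{proof}
By Lemma \ref{lp} and H\"older's inequality, we may choose the sequence so that, for every $n$, the variables $(x_i-1)/\sqrt\epsilon$ built on bouquets with areas $\epsilon/n$ converge in $*$-moments to variables $Y_i^{(n)}$. These satisfy $\|Y_i^{(n)}\|_p=O(n^{-1/2})$. Set $Y_i=Y_i^{(1)}$.

A product of two factors $x_i-1$ is $O(\epsilon)$ in every $L^p$. Hence the limits are skew-adjoint. For the same reason, ${\rm B}_2$ shows that they are exchangeable, and ${\rm B}_1$ that the $Y_i$ are distributed as the sums of consecutive blocks of $n$ variables $Y^{(n)}$. By ${\rm B}_4$, a moment in which some index occurs only once is zero.

Expand a moment of the $Y_i$ in terms of the $Y^{(n)}$. The terms in which some index occurs three times or more contribute $O(n^{-1/2})$ in total. The others give \eqref{wick}, up to $O(n^{-1})$, with $w(D)$ replaced by $n^{|D|}$ times the moment of $Y^{(n)}$ associated with $D$. Applied to the word $D$ itself, this shows that these numbers converge to the moment $w(D)$ of $Y$ associated with $D$. So \eqref{wick} holds. Property ${\rm W}_1$ is clear, ${\rm W}_2$ follows from ${\rm B}_4$, and $c(w)=\lim\|x-1\|_2^2/\epsilon=c$.

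Applying ${\rm B}_2$ twice, we see that conjugating $x_1$ and $x_2$ by $g=x_1x_2$ preserves the distribution. In every $L^p$,
\[gx_1g^{-1}-x_1=[x_2-1,x_1-1]+O(\epsilon^{3/2}),\]
and similarly for $x_2$. Write the invariance of a moment of the $(x_i-1)/\sqrt\epsilon$, divide by $\sqrt\epsilon$, and pass to the limit. We find that $\tau_w$ vanishes on the range of the derivation $Y_1\mapsto[Y_2,Y_1]$, $Y_2\mapsto[Y_1,Y_2]$. For a word as in ${\rm W}_3$, the terms which come from differentiating $Y_2$ contain this letter only once, and vanish. The remaining terms give ${\rm W}_3$.
\end{proof}

\subsection{Reconstruction of the field}

\begin{proposition}\label{unique}
The field is determined in distribution by $\theta$ and by any weight system $w$ given by Proposition \ref{limit}.
\end{proposition}

\begin{proof}
Let $v$ be a word of length $L$ in the free group, and set $\Psi(t)=\chi_t(v)$. We compute the finite difference of $\Psi$ of order $m$, with step $\epsilon$, in the directions $i_1,\ldots,i_m$.

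Introduce new loops of area $\epsilon$ next to the old ones, with holonomies $1+y_1,\ldots,1+y_m$. In $v$, replace $x_i$ by $x_i\prod_{k:i_k=i}(1+y_k)$ and expand. By ${\rm B}_1$, the finite difference is the sum of the traces of those terms in which each $y_k$ or its adjoint occurs at least once.

By ${\rm B}_4$, a letter which occurs exactly once factors out as its trace, which is $\epsilon(\pm i\theta-c/2)+O(\epsilon^2)$. We bound the rest by H\"older's inequality, the $x_i$ being unitary. The terms in which some letter occurs three times or more are $O(\epsilon^{m+1/2})$, and there are at most $(L+L^2)^m$ other terms. By \eqref{wick} and \eqref{bound}, $\|Y_1\|_{2k}^{2k}\leq(2c)^kk!$. Along our sequence, the finite difference is therefore at most $(M^mm!+o(1))\epsilon^m$, uniformly in $t$, for a constant $M$ which does not depend on $m$.

The distributional derivatives of order $m$ of $\Psi$ are thus bounded by $M^mm!$. So $\Psi$ is smooth and real analytic on the closed orthant, and is determined by its derivatives at $t=0$. At this point all the $x_i$ are equal to $1$, and the expansion above expresses these derivatives in terms of $\theta$, $c$ and the moments of the $Y_k$. We conclude by ${\rm B}_3$.
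\end{proof}

For $m=1$ and $\theta=0$, the same computation gives
\begin{equation}\label{lipschitz}
|\partial_{t_i}\chi_t(v)|\leq\tfrac c2\,n_i^2,
\end{equation}
where $n_i$ is the number of occurrences of $x_i^{\pm1}$ in $v$. Indeed, there are $n_i$ terms with one letter, each of modulus at most $c\epsilon/2+o(\epsilon)$, and $\binom{n_i}2$ terms with two letters, each of modulus at most $c\epsilon+o(\epsilon)$.

\section{The classification}\label{sec final}

\subsection{Uncorrelated fields}

\begin{theorem}\label{main}
A function $\chi$ on $\Loop$ is the distribution of an uncorrelated holonomy field if and only if it has the form \eqref{formula}.
\end{theorem}

\begin{proof}
We first check that \eqref{formula} defines such a field. Each factor does, by its description on lassos and its continuity \cite[Sections 4 and 5]{Levy}; the factor involving $\sigma$ is a Yang-Mills field for ${\rm U}(1)$. For $\chi_{G,\rho}$, property ${\rm HF}_5$ follows from independence and Schur's lemma. The phase has drift $\theta$ and trivial weight system. The other factors have drift $0$. On small loops, Brownian motion on a group is asymptotically Gaussian and free unitary Brownian motion is asymptotically semicircular. The weight systems of these factors are thus respectively the Gaussian one with parameter $\sigma$, the free one with parameter $b_j$, and $w_{\g_k,\rho_k}$. Under finite tensor products, drifts are added and weight systems are convolved.

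For infinite products, we use a result of L\'evy \cite[Section 5.4]{Levy}. Each loop $l$ of a dense class, the elementary loops, is a word in a lasso basis for which $\sum_it_in_i^2\leq|l|^2/4\pi$, where $|l|$ is the length of $l$. By \eqref{lipschitz} and continuity, a factor $\chi'$ with drift $0$ and constant $c'$ satisfies $|1-\chi'(l)|\leq c'|l|^2$ for all $l$. The product \eqref{formula} therefore converges uniformly on loops of bounded length. Its limit is continuous, central and positive definite, and the GNS construction gives a family with the properties ${\rm HF}_1$, ${\rm HF}_2$, ${\rm HF}_3$ and ${\rm HF}_5$.

For a positively oriented simple loop of area $t$, each such factor satisfies $\chi'(l^k)=1-k^2c't/2+o(t)$. By \eqref{lipschitz} and dominated convergence, $\chi(l^k)=1+t(ik\theta-k^2c/2)+o(t)$, where $c=\sigma+\sum b_j+\sum c_k$. Property ${\rm HF}_4$ follows, since $\tau(|h_l-1|^4)=6-8\Re\chi(l)+2\Re\chi(l^2)$. Splitting the product into a finite part and a tail, and applying \eqref{bound} to the tail, we see that its weight system is the convolution of those of the factors.

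Conversely, consider a holonomy field which satisfies ${\rm B}_4$. Let $\theta$ be its drift and $w$ a weight system given by Proposition \ref{limit}. By Theorem \ref{weights} and the above, there is a field of the form \eqref{formula} with the same drift and weight system, the groups $G_k$ being taken simply connected. By Proposition \ref{unique}, the two fields have the same distribution.
\end{proof}

Truncating the products and approximating $\Phi$ by the unitary groups, we obtain the following consequence.

\begin{corollary}
Every uncorrelated holonomy field is, up to a phase $\exp(i\theta\int\n_l)$, a pointwise limit of functions $\chi_{G,\rho}$ with $G$ a compact connected Lie group.
\end{corollary}

\subsection{Master fields}

\begin{theorem}\label{factor}
A holonomy field generates a factor if and only if its distribution has the form \eqref{formula factor}, with $\sum b_j<\infty$. The drift $\theta$ and the multiset of the $b_j$ are uniquely determined.
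\end{theorem}

\begin{proof}
Assume that $\A$ is a factor. By Lemma \ref{central}, property ${\rm B}_4$ holds, and the proof of Theorem \ref{main} shows that $\chi$ has the form \eqref{formula}. Restrict $\chi$ to the countable group of piecewise affine loops with rational vertices. This group generates $\A$, so that $\chi$ is an extreme character of it.

If $\sigma>0$ or $K\neq\varnothing$, then $\chi$ is the expectation of a random character $l\mapsto\tr\,\rho(H_l)\,\chi'(l)$, where $\chi'$ is the product of the other factors. By extremality, this random character is almost surely constant. This is absurd, because for a simple loop $\chi'(l)\neq0$ and $\tr\,\rho(H_l)$ is not constant.

Conversely, assume \eqref{formula factor}. Let $l_1,l_2$ be loops in a graph, and let $g$ be a lasso around a new face of area $T$, placed outside this graph. For the $j$-th factor $\Phi_j$, freeness gives
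\[\Phi_j(gl_1g^{-1}l_2)=e^{-b_jT}\Phi_j(l_1l_2)+(1-e^{-b_jT})\Phi_j(l_1)\Phi_j(l_2).\]
By dominated convergence, $\chi(gl_1g^{-1}l_2)$ tends to $\chi(l_1)\chi(l_2)$ as $T\to\infty$. Let $z$ be a central element of $\A$. Approximating it in $L^2$ by combinations of holonomies of loops in a graph, and using $h_gzh_g^*=z$, we find $\tau(zz^*)=|\tau(z)|^2$. So $z$ is a scalar.

Finally, for a positively oriented simple loop $l$ of area $t$, one has $\Phi(l^2)=e^{-t}(1-t)$, hence
\[\chi(l^2)=e^{2i\theta t}\prod_{j\in J}e^{-b_jt}(1-b_jt).\]
The zeros of this entire function of $t$ determine the $b_j$, and then $\theta$.
\end{proof}

The last formula singles out the master field by its values on one family of loops.

\begin{corollary}
The master field is the only holonomy field which generates a factor and satisfies $\chi(l^2)=e^{-t}(1-t)$ for all $t>0$ and all simple piecewise affine loops $l$ of area $t$.
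\end{corollary}

\begin{thebibliography}{99}

\bibitem{AS} M.~Anshelevich and A.~N. Sengupta. Quantum free Yang-Mills on the plane. \emph{J. Geom. Phys.}, 62:330--343, 2012.

\bibitem{BarNatan} D.~Bar-Natan. On the Vassiliev knot invariants. \emph{Topology}, 34:423--472, 1995.

\bibitem{Biane} P.~Biane. Free Brownian motion, free stochastic calculus and random matrices. In \emph{Free probability theory}, Fields Inst. Commun. 12, pages 1--19. Amer. Math. Soc., 1997.

\bibitem{BS} M.~Bo\.zejko and R.~Speicher. Interpolations between bosonic and fermionic relations given by generalized Brownian motions. \emph{Math. Z.}, 222:135--160, 1996.

\bibitem{CDG} G.~C\'ebron, A.~Dahlqvist and F.~Gabriel. The generalized master fields. \emph{J. Geom. Phys.}, 119:34--53, 2017.

\bibitem{CDM} S.~Chmutov, S.~Duzhin and J.~Mostovoy. \emph{Introduction to Vassiliev knot invariants}. Cambridge University Press, 2012.

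\bibitem{CSS} D.~Corfield, H.~Sati and U.~Schreiber. Fundamental weight systems are quantum states. \emph{Lett. Math. Phys.}, 113, 2023.

\bibitem{Dahlqvist} A.~Dahlqvist. Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike-Schur-Weyl duality and spin networks. arXiv:2603.11374, 2026.

\bibitem{DN} A.~Dahlqvist and J.~Norris. Yang-Mills measure and the master field on the sphere. \emph{Comm. Math. Phys.}, 377:1163--1226, 2020.

\bibitem{DR} S.~Doplicher and J.~E. Roberts. A new duality theory for compact groups. \emph{Invent. Math.}, 98:157--218, 1989.

\bibitem{Gabriel} F.~Gabriel. Planar Markovian holonomy fields. arXiv:1501.05077.

\bibitem{GK} R.~Gohm and C.~K\"ostler. Noncommutative independence from the braid group $\mathbb B_\infty$. \emph{Comm. Math. Phys.}, 289:435--482, 2009.

\bibitem{GM} M.~Gu\c{t}\u{a} and H.~Maassen. Generalised Brownian motion and second quantisation. \emph{J. Funct. Anal.}, 191:241--275, 2002.

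\bibitem{tHooft} G.~'t Hooft. A planar diagram theory for strong interactions. \emph{Nuclear Phys. B}, 72:461--473, 1974.

\bibitem{JX} M.~Junge and Q.~Xu. Noncommutative Burkholder/Rosenthal inequalities. \emph{Ann. Probab.}, 31:948--995, 2003.

\bibitem{Levy} T.~L\'evy. The master field on the plane. \emph{Ast\'erisque}, 388, 2017. Section numbers refer to arXiv:1112.2452.

\bibitem{Okounkov} A.~Okounkov. Thoma's theorem and representations of the infinite bisymmetric group. \emph{Funct. Anal. Appl.}, 28:100--107, 1994.

\bibitem{OU} J.~C. Oxtoby and S.~M. Ulam. Measure-preserving homeomorphisms and metrical transitivity. \emph{Ann. of Math.}, 42:874--920, 1941.

\bibitem{RSS} G.~Regts, A.~Schrijver and B.~Sevenster. On partition functions for 3-graphs. \emph{J. Combin. Theory Ser. B}, 121:421--431, 2016.

\bibitem{Singer} I.~M. Singer. On the master field in two dimensions. In \emph{Functional analysis on the eve of the 21st century, Vol.~1}, Progr. Math. 131, pages 263--281. Birkh\"auser, 1995.

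\bibitem{Thoma} E.~Thoma. Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe. \emph{Math. Z.}, 85:40--61, 1964.

\bibitem{Vogel} P.~Vogel. Algebraic structures on modules of diagrams. \emph{J. Pure Appl. Algebra}, 215:1292--1339, 2011.

\bibitem{Witten} E.~Witten. The $1/N$ expansion in atomic and particle physics. In \emph{Recent developments in gauge theories}, pages 403--419. Plenum, 1980.

\end{thebibliography}

\end{document}
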